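\documentclass[11pt,leqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newcommand{\ve}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}

\title{Non-integrability of the double pendulum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the planar double pendulum is non-integrable for every choice of masses and lengths. It has no non-constant real-analytic or meromorphic first integral on any sufficiently high energy level, nor on any level above the maximum of the potential outside a countable set. The same holds for pendula made of two arbitrary rigid bodies, apart from the two classical integrable cases. For equal masses and lengths, and for all masses and lengths outside a proper analytic set, we also show that every high energy level contains a horseshoe.
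\end{abstract}
\maketitle

\section{Introduction}

A double pendulum consists of two rigid bodies moving in a vertical plane under gravity. The first is hinged at a fixed point and the second is hinged to the first. It is the usual classroom demonstration of chaos, and its irregular behaviour is well documented by experiments and simulations, see for instance \cite{SGWY}. In terms of two angles $(\theta_1,\theta_2)\in\T^2$, its energy is $H=T+V$, where
\begin{equation}\label{eq:energy}
T=\tfrac12\big(a\dot\theta_1^2+2b\cos(\theta_2-\theta_1)\dot\theta_1\dot\theta_2+c\dot\theta_2^2\big),
\qquad
V=-\re\big(\gamma_1e^{i\theta_1}+\gamma_2e^{i\theta_2}\big).
\end{equation}
Here $a,c>0$, $0\le b<\sqrt{ac}$ and $\gamma_1,\gamma_2\in\mathbb C$. For point masses $m_1,m_2$ on massless rods of lengths $l_1,l_2$, in units where the acceleration of gravity is one,
\begin{equation}\label{eq:points}
a=(m_1+m_2)l_1^2,\quad b=m_2l_1l_2,\quad c=m_2l_2^2,\quad
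\gamma_1=(m_1+m_2)l_1,\quad\gamma_2=m_2l_2 .
\end{equation}

Two integrable cases are classical. If $b=0$, the system splits into two simple pendula. If $\gamma_1=\gamma_2=0$, the angular momentum is conserved. Neither case occurs in \eqref{eq:points}. This leaves a long-standing question: \emph{is the double pendulum integrable for any other values of the parameters?}

The rigorous answers that we know concern parts of the parameter space. Splitting of separatrices has been proved near integrable limits by Burov \cite{Bur} and Dullin \cite{Dul}, and for small mass ratio by Moauro and Negrini \cite{MN} and Ivanov \cite{Iva}. Bolotin and Negrini \cite{BN} gave a variational criterion, which applies to energies near the maximum of the potential when the parameters satisfy an explicit inequality. The chaotic orbits of \cite{KBKB} rest on numerically computed connections. Differential Galois theory has been applied to constrained versions of the system in \cite{SS}. For the double pendulum itself, that method lacks an explicit non-constant solution to start from.

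Our variational formulation draws on Baranzini's paper \cite{Bar} on billiards with $n$ attracting centres, continued in \cite{BT}. There, non-integrability comes from minimizers of the Jacobi--Maupertuis length in homotopy classes with a large winding number. These minimizers follow the stable and unstable manifolds of a closed orbit, and a reflecting wall brings them back from one manifold to the other. We use the same kind of minimizers. The closed orbit is now the rotation of the folded pendulum, and each minimizing loop makes one full turn of the second body relative to the first.

We show that a first integral would make the length of such a loop independent of its base point, for all large winding numbers. For a fixed homotopy class, this property holds either at isolated energies or at all energies above the maximum of $V$. In the second case an explicit integral for the weightless pendulum must vanish. The main new step is to prove that these integrals cannot all vanish. We do so by continuing them to complex angular momenta, where no condition on the parameters is needed.

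\subsection{Main results}

Let $h_*=\max V=|\gamma_1|+|\gamma_2|$ and $\Sigma_h=\{H=h\}$. For $h>h_*$, the level $\Sigma_h$ is a compact connected real-analytic manifold.

\begin{definition}
A function is \emph{meromorphic} if it is a quotient $P/Q$ of real-analytic functions with $Q\not\equiv0$. It is a \emph{first integral} if its derivative along the flow vanishes wherever $Q\ne0$.
\end{definition}

\begin{thm}\label{thm:main}
Assume that $b>0$ and $(\gamma_1,\gamma_2)\neq(0,0)$. There is a bounded and at most countable set $\mathcal E$ such that, for every $h\in(h_*,\infty)\setminus\mathcal E$, all meromorphic first integrals on $\Sigma_h$ are constant. In particular, every meromorphic first integral on the phase space is functionally dependent on $H$.
\end{thm}

\begin{rem}
Thus the two classical cases are the only ones with a second real-analytic or meromorphic integral, and no double pendulum \eqref{eq:points} is integrable. The integrals are not required to depend on the parameters in any way, or to extend to a prescribed complex domain.
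\end{rem}

Our second result concerns chaotic motions.

\begin{thm}\label{thm:chaos}
There is a real-analytic function $M$ of $(m_1,m_2,l_1,l_2)\in(0,\infty)^4$ with the following properties.
\begin{itemize}
\item $M\neq0$ when $m_1=m_2$ and $l_1=l_2$. Hence $\{M=0\}$ is nowhere dense and has measure zero.
\item If $M\neq0$, then for all sufficiently large $h$ the pendulum \eqref{eq:points} has a hyperbolic periodic orbit in $\Sigma_h$ with a transverse homoclinic orbit. Consequently, a return map is conjugate to a Bernoulli shift on a compact invariant set, and the flow on $\Sigma_h$ has positive topological entropy.
\end{itemize}
\end{thm}

\begin{rem}
We do not know whether $\mathcal E$ can be taken empty, or whether $M$ ever vanishes. So non-integrability is proved for all masses and lengths, while positive entropy is proved only when $M\ne0$. We make no claim about individual levels $h\le h_*$.
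\end{rem}

The paper is organized as follows. Section \ref{sec:var} relates first integrals to length-minimizers. Section \ref{sec:winding} studies the minimizers with large winding number and proves Theorem \ref{thm:main}, except for the boundedness of $\mathcal E$. Section \ref{sec:high} proves that last point and Theorem \ref{thm:chaos}. Appendix \ref{app} contains the estimate for equal masses and lengths.

\section{Variational set-up and the JM metric}\label{sec:var}

\subsection{The Jacobi--Maupertuis metric}

From now on $b>0$ and $(\gamma_1,\gamma_2)\ne(0,0)$. Exchanging the two indices, and $a$ with $c$, preserves the form of \eqref{eq:energy}. We may therefore assume that $\gamma_1\neq0$.

Set $\theta=\theta_1$ and $\varphi=\theta_2-\theta_1$. Then $2T$ is the metric
\[
g_0=I\,d\theta^2+2B\,d\theta\,d\varphi+c\,d\varphi^2,
\qquad I=a+c+2b\cos\varphi,\qquad B=c+b\cos\varphi,
\]
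whose determinant is $D=ac-b^2\cos^2\varphi$. Both $I$ and $D$ are positive for real $\varphi$. We also write
\[
W=-V=\re\big(\zeta e^{i\theta}\big),\qquad \zeta=\gamma_1+\gamma_2e^{i\varphi},
\]
and consider the real-analytic family of metrics
\[
g_\ve=(1+\ve W)g_0,\qquad \ve\in\mathcal J=(-1/h_*,1/h_*).
\]
Let $h>h_*$ and $\ve=1/h$. By the Jacobi--Maupertuis principle, rescaling the velocities identifies $\Sigma_h$ with the unit tangent bundle of $g_\ve$. This identification is real-analytic and maps orbits to geodesics, so the two flows have the same first integrals. The value $\ve=0$ corresponds to the weightless pendulum.

\subsection{Length-minimizers and first integrals}

We identify the free homotopy classes of $\T^2$ with the vectors $v\in2\pi\mathbb Z^2$, and consider only primitive ones. Each class contains a shortest closed geodesic. We use the following theorem of Hedlund \cite{Hed}, see also \cite[Section 6]{Ban}.

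\smallskip
\emph{On a Riemannian two-torus, the shortest closed geodesics in a primitive class are simple, and two of them are either equal or disjoint. Their lifts to $\mathbb R^2$ minimize the length between any two of their points.}
\smallskip

Let $d_\ve$ be the distance of $g_\ve$ on $\mathbb R^2$, and define
\[
\ell_v(x,\ve)=d_\ve(x,x+v).
\]
This is the least length of a loop in the class $v$ based at $x$. The minimum points of $\ell_v(\cdot,\ve)$ are exactly the points of the shortest closed geodesics in that class.

\begin{lemma}\label{lem:analytic}
If $x_0$ is a minimum point of $\ell_v(\cdot,\ve_0)$, then $\ell_v$ is real-analytic near $(x_0,\ve_0)$.
\end{lemma}

\begin{proof}
The points $x_0$ and $x_0+v$ lie on a complete minimizing geodesic. Hence they are not conjugate along it, and no other minimizer joins them. The implicit function theorem gives a geodesic segment from $x$ to $x+v$ that depends analytically on $(x,\ve)$, and is the only one near the original segment. As $(x,\ve)\to(x_0,\ve_0)$, the minimizers from $x$ to $x+v$ converge to the original segment. So they eventually coincide with the segments just constructed.
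\end{proof}

\begin{definition}
We denote by $E_v$ the set of $\ve\in\mathcal J$ for which $\ell_v(\cdot,\ve)$ is constant. Equivalently, the shortest closed geodesics of $g_\ve$ in the class $v$ fill the torus.
\end{definition}

The next lemma is a version for geodesics of a dichotomy proved for twist maps by Arnaud, Massetti and Sorrentino \cite{AMS}.

\begin{lemma}\label{lem:dichotomy}
Either $E_v=\mathcal J$, or $E_v$ is discrete.
\end{lemma}

\begin{proof}
The set $E_v$ is closed in $\mathcal J$, since $\ell_v$ is continuous. Let $\ve_0$ be an accumulation point of $E_v$. By Lemma \ref{lem:analytic}, $\ell_v$ is analytic on $\T^2\times\mathcal J'$ for some open interval $\mathcal J'\ni\ve_0$. For any $x,x'$, the zeros of $\ve\mapsto\ell_v(x,\ve)-\ell_v(x',\ve)$ accumulate at $\ve_0$. Hence $\mathcal J'\subset E_v$. The set of accumulation points of $E_v$ is therefore open and closed in $\mathcal J$.
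\end{proof}

We now show that a first integral forces almost every class to fill the torus. The first step uses the finite topology of analytic sets, in the manner of Kozlov \cite{Koz}.

\begin{lemma}\label{lem:integral}
If the geodesic flow of $g_\ve$ has a non-constant meromorphic first integral, then $\ve\in E_v$ for all but finitely many primitive $v$.
\end{lemma}

\begin{proof}
Let $\Phi_t$ be the flow on the unit tangent bundle, and let $F=P/Q$ be the integral. By analytic continuation,
\begin{equation}\label{eq:invariance}
(P\circ\Phi_t)\,Q=P\,(Q\circ\Phi_t)\qquad\text{for all }t .
\end{equation}
The function $\rho=Q^2\,|Q\,dP-P\,dQ|^2$, computed in any analytic metric, is analytic and not identically zero. Let $Z$ be the set of points at which $\rho\circ\Phi_t$ vanishes for all $t$. The ring of analytic functions on a compact analytic manifold is Noetherian \cite{Fri}. Hence $Z$ is a compact invariant analytic set of dimension at most two. By \cite{Loj}, it is homeomorphic to a finite simplicial complex.

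\textbf{Step 1.} We show that the closed orbits contained in $Z$ represent only finitely many classes. Let $Z'\subset Z$ be the set of points with no neighbourhood in $Z$ homeomorphic to the plane. It is invariant and contained in a finite graph, so it contains only finitely many closed orbits. The complement $Z\setminus Z'$ is homeomorphic to the interior of a compact surface, possibly disconnected. The closed orbits in it are pairwise disjoint simple closed curves. On such a surface, these belong to finitely many free homotopy classes.

\textbf{Step 2.} Let $v$ be a primitive class not represented in $Z$, and let $\sigma$ be a shortest closed geodesic in this class. Its orbit contains a point $z$ with $\rho(z)\ne0$. On a small transverse disc at $z$, the function $F$ is an analytic submersion. The return map preserves $F$, by \eqref{eq:invariance}, and an area form $\omega$. Thus it preserves the level curve of $F$ through $z$ and the non-vanishing one-form $\omega/dF$ on that curve. Since it fixes $z$, it is the identity on the curve near $z$.

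So $\sigma$ belongs to a smooth one-parameter family of distinct closed geodesics. By the first variation formula they all have the same length, and so they are all shortest in the class $v$. They are simple and pairwise disjoint. By invariance of domain, they cover an open subset of $\T^2$.

The minimum set of $\ell_v(\cdot,\ve)$ therefore has non-empty interior. By Lemma \ref{lem:analytic}, the function $\ell_v(\cdot,\ve)$ is analytic near each point of the closure of this interior, and hence constant near that point. The interior is thus closed, and equals $\T^2$.
\end{proof}

\section{Minimizers with large winding number}\label{sec:winding}

By Lemmas \ref{lem:dichotomy} and \ref{lem:integral}, we need infinitely many primitive classes with $E_v\neq\mathcal J$. This can be tested at $\ve=0$.

\subsection{The weightless pendulum}

The unit speed geodesics of $g_0$ conserve the angular momentum $J=I\dot\theta+B\dot\varphi$. Writing $w=\dot\varphi$, we have
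\begin{equation}\label{eq:free}
Dw^2=I-J^2,\qquad dt=\frac{d\varphi}{w},\qquad
d\theta=\Big(\frac{J}{Iw}-\frac BI\Big)d\varphi .
\end{equation}
Let $I_0=I(\pi)=\min I$ and $J_0=\sqrt{I_0}$. For $J=\pm J_0$, the circle $\varphi=\pi$ is a hyperbolic closed geodesic. It describes the rigid rotation of the folded pendulum.

For $|J|<J_0$ and $w>0$, the angle $\varphi$ is increasing. During one turn of $\varphi$, the angle $\theta$ advances by
\[
\Delta(J)=\int_0^{2\pi}\Big(\frac{J\sqrt D}{I\sqrt{I-J^2}}-\frac BI\Big)d\varphi .
\]
We have $\Delta'=\int_0^{2\pi}\sqrt D\,(I-J^2)^{-3/2}d\varphi>0$, and $\Delta\to\pm\infty$ as $J\to\pm J_0$. So for each $n\in\mathbb Z$ there is a unique $j_n\in(-J_0,J_0)$ with $\Delta(j_n)=2\pi n$, and $j_n\to\pm J_0$ as $n\to\pm\infty$.

The geodesics with $J=j_n$ and $w>0$ are closed, lie in the class $v_n=(2\pi n,2\pi)$, and fill the torus. Their velocities are dual to the one-form $J\,d\theta+(B\dot\theta+cw)\,d\varphi$. This form has unit norm, and it is closed because its coefficient of $d\varphi$ depends only on $\varphi$. Hence these geodesics are the shortest in their class. As $|n|\to\infty$ they approach the stable and unstable manifolds of the folded rotation, like the minimizers in \cite{Bar}.

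Let $\sigma_n$ be the one through $(0,0)$, followed for one period, and consider Poincar\'e's integral
\[
M_n=\int_{\sigma_n}\zeta e^{i\theta}\,dt .
\]

\begin{lemma}\label{lem:variation}
If $M_n\ne0$, then $E_{v_n}$ is discrete.
\end{lemma}

\begin{proof}
The minimizer based at $(\theta_0,0)$ is the translate of $\sigma_n$ by $\theta_0$. By Lemma \ref{lem:analytic} and the first variation formula,
\[
\partial_\ve\ell_{v_n}\big((\theta_0,0),0\big)=\tfrac12\re\big(e^{i\theta_0}M_n\big).
\]
This depends on $\theta_0$, so $E_{v_n}\neq\mathcal J$. Now apply Lemma \ref{lem:dichotomy}.
\end{proof}

\subsection{Complex angular momenta}\label{sub:complex}

Let $\kappa\in\mathbb C\setminus(-\infty,0]$, and let $J$ be the principal square root of $\kappa$. Formulas \eqref{eq:free} define one-forms $dt$ and $d\theta$ on the curve
\[
\mathcal C_\kappa=\{(\varphi,w)\in\mathbb C^2:\ D(\varphi)w^2=I(\varphi)-\kappa\}.
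\]
We call the zeros of $I-\kappa$ \emph{turning points}. Over a region where $ID\neq0$ and the turning points are simple, $\mathcal C_\kappa$ is a double cover branched at the turning points, and both forms are holomorphic. We study the linear equation
\begin{equation}\label{eq:linear}
df+if\,d\theta=\zeta\,dt ,
\qquad\text{that is,}\qquad d\big(fe^{i\theta}\big)=\zeta e^{i\theta}dt .
\end{equation}
Take a closed path, possibly closed only modulo $2\pi$ in $\varphi$, and let $m=\exp(i\oint d\theta)$ be its \emph{multiplier}. If $m\ne1$, exactly one solution is periodic along the path. Its value at the starting point $p$ is
\begin{equation}\label{eq:periodic}
f(p)=\frac1{m-1}\oint\zeta e^{i(\theta-\theta(p))}dt .
\end{equation}
If $m=1$, all solutions are periodic when the integral in \eqref{eq:periodic} vanishes, and none is otherwise. We use three particular solutions.

\emph{The solutions $f^\pm$.} Let $\Omega=\mathbb C\setminus\big((-\infty,0]\cup[I_0,\infty)\big)$. For $\kappa\in\Omega$, the real $\varphi$-axis has two lifts, $w=\pm\sqrt{I-\kappa}/\sqrt D$, where we take principal roots. For real $\kappa$ their multipliers are $e^{i\Delta(\pm J)}$, which are not constant. Hence the periodic solutions $f^\pm$ on the two lifts are meromorphic functions of $\kappa\in\Omega$.

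\emph{The solution $f^0$.} Fix a small $r>0$ such that, on the disc $U=\{|\varphi-\pi|\le r\}$, we have $D\ne0$ and $\re I>0$, and $I=I_0$ only at $\pi$. For $\kappa\neq I_0$ close to $I_0$, the disc $U$ contains two turning points, and the part of $\mathcal C_\kappa$ above it is an annulus. On its two boundary circles, $w$ is holomorphic in $\kappa$ near $I_0$, including at $I_0$.

At $\kappa=I_0$ we have $w=\pm\lambda(\varphi-\pi)+O((\varphi-\pi)^2)$, where $\lambda=\sqrt{b/D(\pi)}$. By the residue theorem, the multipliers of the boundary circles are $\exp(\mp2\pi/(\lambda J_0))\neq1$. So for $\kappa\ne I_0$ near $I_0$, equation \eqref{eq:linear} has a unique single-valued solution $f^0$ on the annulus. By \eqref{eq:periodic}, its boundary values are holomorphic in $\kappa$ in a full neighbourhood of $I_0$.

We now compare these solutions. Start from the value of $f^0$ at the point above $\pi+r$ with $\pm\re w>0$. Continue it as a solution of \eqref{eq:linear} along the real segment up to $3\pi-r$. From the result, subtract the value of $f^0$ at the point above $\pi-r$ with $\pm\re w>0$. Call the difference $A^\pm(\kappa)$. There is no turning point on $[\pi+r,3\pi-r]$, so $A^\pm$ is holomorphic near $I_0$.

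For real $\kappa<I_0$ near $I_0$, both lifts of $[\pi-r,\pi+r]$ lie in the annulus. Therefore $A^\pm(\kappa)=0$ exactly when $f^0$ extends to a periodic solution on the corresponding lift of the real axis. The substitution $(J,w)\mapsto(-J,-w)$ preserves $d\theta$ and reverses $dt$. Hence, for all large $n>0$,
\begin{equation}\label{eq:AM}
A^+(j_n^2)=0\iff M_n=0,
\qquad
A^-(j_{-n}^2)=0\iff M_{-n}=0 .
\end{equation}

\begin{prop}\label{prop:key}
The functions $A^+$ and $A^-$ do not both vanish identically.
\end{prop}

\begin{proof}
Suppose that they do. We derive an identity that depends analytically on a turning point, and contradict it by sending the turning point to infinity.

\textbf{Step 1.} Consider the simply connected domain
\[
\mathcal T=\{0<\re\varphi<\pi,\ \im\varphi>0\}\ \cup\ \{|\varphi-\pi|<r,\ \im\varphi>0\}.
\]
The zeros of $ID$ lie on the lines $\re\varphi\in\pi\mathbb Z$ and outside $U$, so none is in $\mathcal T$. The function $I$ is injective on $\mathcal T$ and maps it into $\Omega$.

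Take $\tau\in\mathcal T$ and $\kappa=I(\tau)$. The part of $\mathcal C_\kappa$ above $\mathcal T$ is a double cover branched only at $\tau$, so it is simply connected. Its boundary contains the two lifts of the real segment $(0,\pi+r)$. Thus each of $f^+$ and $f^-$ extends to a holomorphic solution on this cover. Let $F^\pm(\tau)$ be their values at the branch point.

The functions $F^\pm$ are meromorphic on $\mathcal T$. Indeed, we can integrate \eqref{eq:linear} along the segment from $\varphi_*=\pi-r/2$ to $\tau$. The substitution $\varphi=\tau+(\varphi_*-\tau)\xi^2$ removes the singularity at the endpoint, and gives integrals that are holomorphic in $\tau$.

Now let $\tau=\pi+is$ with $s>0$ small, so that $\kappa$ is real and slightly less than $I_0$. Exclude the countably many values for which one of the multipliers $e^{i\Delta(\pm J)}$ equals $1$. Since $A^\pm(\kappa)=0$, uniqueness of periodic solutions shows that both $f^+$ and $f^-$ are continuations of $f^0$. So $F^+(\tau)=F^-(\tau)$. By the identity theorem,
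\begin{equation}\label{eq:identity}
F^+\equiv F^-\qquad\text{on }\mathcal T .
\end{equation}

\textbf{Step 2.} Take $\tau=\pi/2+is$ with $s\to+\infty$, and integrate \eqref{eq:linear} along $\varphi=\pi/2+iy$, $0\le y\le s$. Put $S=\sinh s$, $Y=\sinh y$ and $R=\sqrt{1-Y/S}$. On this path $\cos\varphi=-iY$, so
\begin{gather*}
I=a+c-2ibY,\qquad B=c-ibY,\qquad D=ac+b^2Y^2,\qquad \zeta=\gamma_1+i\gamma_2e^{-y},\\
w=\pm e^{i\pi/4}\sqrt{2bS}\,\frac R{\sqrt D},\qquad
J=e^{-i\pi/4}\sqrt{2bS}\,\big(1+O(1/S)\big).
\end{gather*}
The sign is that of the lift from which we start. Equation \eqref{eq:linear} gives
\begin{equation}\label{eq:F}
F^\pm(\tau)=f^\pm(\pi/2)\,G^\pm(0)+\int_0^s\zeta\,G^\pm(y)\,\frac{i\,dy}{w},
\qquad
G^\pm(y)=\exp\Big(-i\int_y^s\frac{d\theta}{dy'}\,dy'\Big).
\end{equation}

We first estimate $G^\pm$. Since $B/I=\frac12+O(e^{-y})$ and $\sqrt D/I=\frac i2+O(e^{-y})$, we have
\[
i\frac{d\theta}{dy}=\frac BI-\frac J{Iw}=\frac12\mp\frac1{2R}+O\Big(\frac{e^{-y}}R\Big),
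\]
uniformly for $s\ge1$ and $0\le y<s$. Set $u=s-y$ and $q(u)=\sqrt{1-e^{-u}}$. The inequality $Y/S\le e^{-u}$ gives $q\le R\le1$. Moreover, $R\to q$ as $s\to\infty$ with $u$ fixed. A differentiation shows that
\[
\int_0^u\frac{du'}{q(u')}=u+2\log\big(1+q(u)\big).
\]
The integral of the error term $e^{-y}/R$ over $[0,s]$ is bounded uniformly in $s$. Also $-\frac12\pm\frac1{2R}\le\frac12(\frac1q-1)$, and the right-hand side is integrable over $u>0$. Hence $G^\pm$ is uniformly bounded. For fixed $u$, the integral of the error term over $[s-u,s]$ tends to zero, and
\[
G^\pm(s-u)\longrightarrow\exp\Big(-\frac u2\pm\Big(\frac u2+\log(1+q)\Big)\Big)=1\pm q .
\]
For the lower sign we used $e^{-u}=1-q^2$.

Next we show that the first term in \eqref{eq:F} tends to zero. On the lifts of the real axis, $1/w\to0$ and $J/w\to\mp i\sqrt D$ uniformly. So $e^{i\theta}$ stays bounded over one period, and the moduli of the multipliers tend to
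\[
\exp\Big(\pm\int_0^{2\pi}\frac{\sqrt D}{I}\,d\varphi\Big)\ne1 .
\]
Formula \eqref{eq:periodic} then gives $f^\pm(\pi/2)\to0$.

Finally,
\[
\frac iw=\pm e^{i\pi/4}\sqrt{2bS}\cdot\frac{\sqrt D}{2bS\,R}.
\]
The last factor is at most a constant times $e^{-u}/q$, which is integrable. For fixed $u$ it converges to $e^{-u}/(2q)=dq/du$. The function $\zeta$ is bounded and converges to $\gamma_1$. By dominated convergence,
\[
\frac{F^\pm(\pi/2+is)}{e^{i\pi/4}\sqrt{2bS}}\longrightarrow
\pm\gamma_1\int_0^1(1\pm q)\,dq=\gamma_1\Big(\frac12\pm1\Big).
\]
Since $\gamma_1\ne0$, the two limits differ. This contradicts \eqref{eq:identity}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\mathcal E$ be the set of $h>h_*$ for which $\Sigma_h$ carries a non-constant meromorphic first integral.

The numbers $j_{\pm n}^2$ accumulate at $I_0$. By Proposition \ref{prop:key} and \eqref{eq:AM}, the set $N=\{n\in\mathbb Z:M_n\neq0\}$ is therefore infinite. The classes $v_n$ are primitive and distinct. If $h\in\mathcal E$, Lemma \ref{lem:integral} shows that $1/h\in E_{v_n}$ for some $n\in N$. Each of these sets is discrete by Lemma \ref{lem:variation}. Hence $\mathcal E$ is at most countable. Its boundedness is Proposition \ref{prop:bounded} below.

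Now let $P/Q$ be a meromorphic first integral on the phase space. The analytic two-form $(Q\,dP-P\,dQ)\wedge dH$ vanishes at every point of $\Sigma_h$, for each $h>h_*$ outside $\mathcal E$. These levels are dense in $\{H>h_*\}$, so the form vanishes identically. \qed

\section{The high-energy regime}\label{sec:high}

After rescaling the momenta, the flow at energy $h=1/\ve$ is that of the Hamiltonian $\frac12(|p|^2-\ve W)$ on the level
\[
X_\ve=\{|p|^2=1+\ve W\},
\]
where the norm is dual to $g_0$. The angular momentum is $J=p_\theta$, and $\dot J=\frac\ve2\partial_\theta W$. The hyperbolic orbit $\Gamma_0=\{\varphi=\pi,\ J=J_0\}$ continues analytically to a hyperbolic orbit $\Gamma_\ve\subset X_\ve$. We identify $X_\ve$ with $X_0$ by rescaling along the fibres.

\subsection{There are no exceptional high energies}

We use Moser's normal form \cite{Mos56}. Near a hyperbolic fixed point, a real-analytic area-preserving map has real-analytic coordinates $(\xi,\eta)$ in which it reads
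\[
(\xi,\eta)\mapsto\big(\xi\Lambda(\xi\eta),\ \eta/\Lambda(\xi\eta)\big).
\]
The majorants in the proof are uniform when a parameter varies in a small complex neighbourhood. Thus the coordinates of an analytic family depend analytically on the parameter.

\begin{prop}\label{prop:bounded}
For all sufficiently small $\ve>0$, every meromorphic first integral on $X_\ve$ is constant.
\end{prop}

\begin{proof}
Apply the normal form to a return map of $\Gamma_\ve$, and extend $\xi\eta$ along the flow. This gives a first integral $K_\ve$ on a fixed neighbourhood of $\Gamma_0$, analytic also in $\ve$.

\textbf{Step 1.} Any meromorphic first integral $F=P/Q$ satisfies $dF\wedge dK_\ve=0$ near $\Gamma_\ve$. To see this, consider in a small closed square the sets
\[
\{\xi>0,\ \xi\eta=\delta,\ k_1P=k_2Q\},\qquad k_1^2+k_2^2=1 .
\]
Their number of connected components is bounded independently of $\delta,k_1,k_2$, by the uniform finiteness theorem for subanalytic families \cite{BM}. By \eqref{eq:invariance}, a piece of orbit on the hyperbola lies in one such set. The number of its points in the square tends to infinity as $\delta\to0$. For small $\delta>0$, the set therefore contains an arc, and $F$ is constant on that branch of the hyperbola. The claim follows by analytic continuation.

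At $\ve=0$, this shows that $J$ is a power series in $K_0$. Its linear coefficient is non-zero, because $J-J_0$ has a non-zero quadratic part at $\Gamma_0$. Composing with this series, we may assume that
\[
K_\ve=J+\ve K_1+O(\ve^2).
\]
Then $\dot K_1=-\frac12\partial_\theta W$ along the unperturbed flow. Near $\Gamma_0$ we can use $(\theta,\varphi,w)$ as coordinates. The coefficient of $e^{i\theta}$ in the Fourier series of $K_1$ is analytic near $(\varphi,w)=(\pi,0)$, and solves \eqref{eq:linear} with $\zeta$ replaced by $-\frac i4\zeta$. Take $r$ small enough that this coefficient is defined on the annuli of Section \ref{sub:complex}. By uniqueness, it equals $-\frac i4f^0$.

\textbf{Step 2.} Consider the section $\{\varphi=\pi-r,\ w>0,\ J\text{ near }J_0\}$, with coordinates $(\theta,J)$. Transport $K_\ve$ along the flow from $\varphi=\pi+r$ to $\varphi=3\pi-r$. This defines a second function $\tilde K_\ve=J+\ve\tilde K_1+O(\ve^2)$ on the section. By the definition of $A^+$, the coefficient of $e^{i\theta}$ in $\tilde K_1-K_1$ is $-\frac i4A^+(J^2)$.

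Suppose that $X_\ve$ has a non-constant meromorphic first integral $F$. By Step 1, both $K_\ve$ and $\tilde K_\ve$ are functionally dependent on $F$. The function $F$ is not constant on any open part of the section. Hence
\[
0=dK_\ve\wedge d\tilde K_\ve=\ve\,dJ\wedge d(\tilde K_1-K_1)+O(\ve^2).
\]
If this happens along a sequence $\ve\to0^+$, then $\tilde K_1-K_1$ does not depend on $\theta$, and so $A^+\equiv0$. The same argument with $w<0$ and reversed time gives $A^-\equiv0$. This contradicts Proposition \ref{prop:key}.
\end{proof}

\subsection{The symbolic dynamics}

The orbit $\Gamma_0$ has angular velocity $\omega=J_0/I_0$. Consider its homoclinic orbit with $J=J_0$ and $w>0$, passing through $\theta=\varphi=0$ at time zero. Put $z(t)=\zeta e^{i\theta}$ and define
\begin{equation}\label{eq:M}
M=\int_{-\infty}^{\infty}\Big(z-\frac{\dot z}{i\omega}\Big)dt
=\int_{-\pi}^{\pi}\Big[\gamma_1k\,e^{i\theta}+\gamma_2\Big(k-\frac1\omega\Big)e^{i(\theta+\varphi)}\Big]d\varphi,
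\end{equation}
where
\[
k=\frac{dt}{d\varphi}-\frac1\omega\frac{d\theta}{d\varphi}
=\frac{\sqrt{D\,(I-I_0)}}{I}+\frac B{\omega I},
\qquad I-I_0=4b\cos^2\frac\varphi2 .
\]

\begin{proof}[Proof of Theorem \ref{thm:chaos}]
The function $k$ is bounded, and $\theta$ has only logarithmic singularities at $\varphi=\pm\pi$. So the second integral in \eqref{eq:M} converges locally uniformly for complex parameters near the real ones. For \eqref{eq:points} it is real, because $k$ is even and $\theta$ is odd. Thus $M$ is a real-analytic function of the masses and lengths. Lemma \ref{lem:equal} below shows that $M>0$ for equal masses and lengths.

Assume now that $M\ne0$. We apply the Poincar\'e--Melnikov method, see \cite{Koz}. For small $\ve$, consider the lifts of $\Gamma_\ve$ near $\varphi=-\pi$ and $\varphi=\pi$. The unstable manifold of the first contains the graph of a closed form $dS^u$ over $-\pi-r\le\varphi\le0$. The stable manifold of the second contains the graph of a closed form $dS^s$ over $0\le\varphi\le\pi+r$. Both forms have the action of $\Gamma_\ve$ as their period in $\theta$. They depend smoothly on $\ve$ and agree on $\varphi=0$ when $\ve=0$.

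Differentiate the equation $|dS|^2=1+\ve W$ at $\ve=0$. The functions $\partial_\ve S^{u,s}$ then have derivative $W/2$ along the unperturbed orbits. Consider their Fourier coefficients in $\theta$. Those of order $|j|\ge2$ vanish at $\varphi=\mp\pi$ and have constant modulus along the orbits, so they are zero. The coefficients of $e^{i\theta}$ are $\frac14f^{u,s}$, where $f^{u}$ and $f^s$ solve \eqref{eq:linear} and tend to $\zeta(\pi)/(i\omega)$ as $t\to-\infty$ and $t\to+\infty$ respectively. Integrating \eqref{eq:linear} gives $f^u(0)-f^s(0)=M$. Therefore, in the $C^2$ norm,
\[
(S^u-S^s)(\theta,0)=\mathrm{const}(\ve)+\frac\ve2\re\big(Me^{i\theta}\big)+O(\ve^2).
\]
For small $\ve>0$, this function has a non-degenerate critical point. There the two graphs have the same $p_\theta$, and the energy equation gives the same $p_\varphi$. Non-degeneracy means that they meet transversally in $X_\ve$. The remaining assertions follow from the Birkhoff--Smale theorem \cite{Mos73}.
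\end{proof}

\appendix
\section{Equal masses and lengths}\label{app}

\begin{lemma}\label{lem:equal}
If $m_1=m_2$ and $l_1=l_2$, then $M>0$.
\end{lemma}

\begin{proof}
By scaling we may take $a=\gamma_1=2$ and $b=c=\gamma_2=1$. Then $J_0=\omega=1$. With $C=\cos(\varphi/2)$, and primes denoting derivatives in $\varphi$, we have
\begin{gather*}
I=1+4C^2,\qquad D=1+4C^2(1-C^2)\in[1,2],\\
t'=\frac{\sqrt D}{2C},\qquad
\theta'=\frac{t'-2C^2}{1+4C^2},\qquad
k=\frac{2C(\sqrt D+C)}{1+4C^2},
\end{gather*}
and
\[
\frac M2=\int_0^\pi\big[2k\cos\theta+(k-1)\cos(\theta+\varphi)\big]d\varphi .
\]
The identity $(1+2C^2)^2-4C^2D=(2C^2-1)^2(4C^2+1)$ shows that $0\le k\le1$.

First consider $[0,2\pi/3]$, where $C\ge\frac12$. There
\[
k\ge\frac{2C(1+C)}{1+4C^2}\ge\frac34 .
\]
Since $t'\ge\frac12$, we have $\theta'\ge-\frac3{10}$. On $[0,\pi/2]$ we have $t'\le1\le2C^2$, so $\theta'\le0$. On $[\pi/2,2\pi/3]$ we have $t'\le\sqrt2$, so $\theta'\le\frac12$. Hence $-\pi/5\le\theta\le\pi/12$, and $\cos\theta\ge\frac45$. The integrand is thus at least $\frac85k-(1-k)\ge\frac{19}{20}$.

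On $[2\pi/3,\pi]$ the integrand is at least $-1-k$. Moreover $k\le3C$, because $2\sqrt2+2C\le3+12C^2$ for every real $C$. Altogether,
\[
\frac M2\ge\frac{19}{20}\cdot\frac{2\pi}3-\frac\pi3-\int_{2\pi/3}^\pi3\cos\frac\varphi2\,d\varphi
=\frac{3\pi}{10}-6+3\sqrt3>0 .\qedhere
\]
\end{proof}

\end{document}
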